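\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{algo}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathrm{R}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\field}[1]{\par\smallskip\noindent\textbf{#1:} }

\begin{document}
\title[Persistent homology in all dimensions]
{Persistent homology of semi-algebraic sets in all dimensions in singly
exponential time}
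\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the barcodes, in every dimension, of the filtration of a
semi-algebraic set $S\subset\RR^k$ by the sub-level sets of a polynomial, using
$(sd\tau)^{k^{O(1)}}$ bit operations. The input consists of $s$ integer
polynomials of degree at most $d$ and bit size at most $\tau$, and $S$ need not
be closed or bounded. Earlier singly exponential algorithms stopped at a fixed
dimension $\ell$ and had exponent $k^{O(\ell)}$. All the integral homology
groups of $S$ are computed within the same bound, and all its Betti numbers in
polynomial space. For inputs depending on $m$ parameters from an arbitrary real
closed field, the bound holds for arithmetic operations with $k+m$ in place
of $k$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Throughout, $\R$ is a real closed field and $\D\subset\R$ is an ordered domain.
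Suppose that $S\subset\R^k$ is described by $s$ polynomials of degree at most
$d$. Its Betti numbers are then at most $(sd)^{O(k)}$, but computing them from a
triangulation costs $(sd)^{2^{O(k)}}$ operations \cite{BPR}. Whether they can
all be computed in singly exponential time is a long-standing problem of
algorithmic real algebraic geometry \cite{survey}. This is possible for the
Euler--Poincar\'e characteristic, for $b_0$ and $b_1$ \cite{BPR,BPR1}, and for
$b_0,\ldots,b_\ell$ with $\ell$ fixed, where the known bound is
$(sd)^{k^{O(\ell)}}$ \cite{Basu}. To our knowledge, nothing better than a doubly
exponential bound was available for the whole sequence, even for integer input.

\subsection{Persistent homology}
A polynomial $P$ filters $S$ by the sets $S_{\le t}=\{x\in S\mid P(x)\le t\}$.
The barcode of this filtration lists the intervals of $t$ over which homology
classes survive, and it determines the Betti numbers of $S$. Basu and Karisani
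\cite[Theorem 1]{BK} computed the barcodes in dimensions at most $\ell$, for
closed and bounded $S$, with complexity $(sd)^{k^{O(\ell)}}$. In
\cite[Section 5]{BK} they asked for a singly exponential algorithm for the
entire barcode, and for an extension to non-proper maps.

\subsection{Summary of the main contributions}
\begin{enumerate}[1.]
\item We show that an algebraic function of $n$ variables and degree $E$ agrees
to $L$ bits, outside a small set, with one of $(EL)^{O(n^4)}$ explicit functions
whose description size \emph{does not depend on $E$}
(Proposition~\ref{prop:approx}).
\item We give a way of eliminating one variable from a filtered space while
nearly preserving its persistent homology (Proposition~\ref{prop:elim}). With
the first result, it approximates the persistent homology of a Lipschitz
semi-algebraic function to exponentially many bits in singly exponential time
(Theorem~\ref{thm:approx}).
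\item We deduce a singly exponential algorithm for all the homology groups of a
semi-algebraic set given by integer polynomials, and a polynomial space
algorithm for all its Betti numbers (Theorem~\ref{thm:homology}).
\item We answer both questions of Basu and Karisani for integer input, and more
generally for input with polynomially many parameters in $\D$.
\end{enumerate}

\begin{theorem*}[cf. Theorem~\ref{thm:barcode}]
The barcodes in all dimensions of an arbitrary semi-algebraic subset of $\RR^k$,
filtered by a polynomial, can be computed with $(sd\tau)^{k^{O(1)}}$ bit
operations when the coefficients are integers of bit size at most $\tau$.
\end{theorem*}

One case is not settled here. Our exponent depends on the number $m$ of
parameters taken from $\D$, and our bound depends on $\tau$. The arithmetic
bound of \cite{BK} involves neither. So when the input has very many unrelated
non-integer coefficients, or very long integer ones, their bound for fixed
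$\ell$ does not follow from ours.

\subsection{Definition of complexity}
For integer input we count the steps of a deterministic Turing machine. When
elements of $\D$ occur we count arithmetic operations and comparisons in $\D$,
as in \cite{BPR}. A \emph{formula of format $(s,d,\tau)$} is a Boolean
combination of at most $s$ atoms $h>0$, $h=0$, $h<0$, where each $h$ is an
integer polynomial of total degree at most $d$ with coefficients of bit size at
most $\tau$. We assume $k,s,d,\tau\ge2$. All implied constants are absolute.

\subsection{Prior and related work}
The algorithm of \cite{BK} uses the simplicial replacement of \cite{BKsimp}.
That construction covers intersections by contractible sets repeatedly, and each
repetition multiplies the exponent by a power of $k$. Extensions to maps and
diagrams \cite{BKfun} and to several filtration parameters \cite{BB} also work
in bounded homological dimension. The numerical algorithms of \cite{BCL,BCT}
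treat all dimensions, but their cost is a power of a condition number, which may
be doubly exponential or infinite. B\"urgisser and Cucker \cite{BC} proved that
computing any one Betti number of a real algebraic set is
$\mathsf{FPSPACE}$-hard, and raised the question of membership in that class.

Several ideas below have earlier sources. Cutting a curve according to the sizes
of derivatives and then using Taylor polynomials goes back to Yomdin
\cite{Yom87}, Gromov \cite{Gro}, and Bombieri and Pila \cite{BP}. Approximations
whose size is polylogarithmic in the inverse error are studied in
\cite{Yom15,BN,BNZ}. In those works the dimension is fixed, whereas we need
singly exponential dependence on it. Refining each cell using only its own walls
is the idea behind the vertical decomposition of \cite{CEGS}, which is singly
exponential in $s$ but doubly exponential in $d$. We pass to compact sets by a
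theorem of Gabrielov and Vorobjov \cite{GV}. Our treatment of parameters through
the coefficients of polynomials in small quantities follows \cite{BV,BK}.

Section~\ref{sec:statements} contains the definitions and the precise
statements. Section~\ref{sec:finite} proves the three propositions on which the
algorithms rest. Section~\ref{sec:algorithms} describes and analyzes the
algorithms, and Section~\ref{sec:future} lists open problems.

\section{Precise definitions and statements of the main results}
\label{sec:statements}

\subsection{Persistent homology and barcodes}
We use the homology of semi-algebraic sets over $\R$ from \cite[Chapter 6]{BPR}.
It is singular homology when $\R=\RR$, and it is unchanged by real closed
extension. Barcodes and Betti numbers are taken over $\Q$ or over a fixed prime
field. For $u\le v$, let $b_p^{u,v}$ be the rank of the map
$i_p^{u,v}:\HH_p(S_{\le u})\to\HH_p(S_{\le v})$.

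Call $c\in\R$ a \emph{breakpoint} if every open interval around $c$ contains
$u\le v$ such that $i_p^{u,v}$ is not an isomorphism for some $p$. By Hardt
triviality for $P|_S$, there are finitely many breakpoints $c_1<\cdots<c_N$, and
$i_p^{u,v}$ is an isomorphism when $u$ and $v$ lie in the same one of the cells
\[
J_0=(-\infty,c_1),\quad J_1=\{c_1\},\quad J_2=(c_1,c_2),\quad\ldots,\quad
J_{2N}=(c_N,\infty).
\]
For $i\le j$ let $b_p[i,j]$ be the common value of $b_p^{u,v}$ for $u\in J_i$,
$v\in J_j$, $u\le v$. It is $0$ if an index is out of range.

\begin{definition}
The barcode $\mathcal B_p(S,P)$ contains the interval $J_i\cup\cdots\cup J_j$
with multiplicity
\begin{equation}\label{eq:mult}
b_p[i,j]-b_p[i-1,j]-b_p[i,j+1]+b_p[i-1,j+1].
\end{equation}
\end{definition}

This is the usual interval decomposition. For closed and bounded $S$ all bars
have the form $[u,v)$, and we recover the barcode of \cite{BK}. In general either
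end may be open or closed, which is the information that \cite{BK} records by
indexing with the real spectrum.

Two persistence modules $(M_t)_{t\in\RR}$ and $(N_t)_{t\in\RR}$ are
\emph{$\eps$-interleaved} if there are maps $M_t\to N_{t+\eps}$ and
$N_t\to M_{t+\eps}$, natural in $t$, whose composites in either order are the
structure maps. The parameters of successive interleavings add.

\begin{lemma}\label{lem:window}
Suppose that $M$ and $N$ are $\eps$-interleaved, and that
$M_{t-\eps}\to M_{t+\eps}$ and $N_t\to N_{t+2\eps}$ are isomorphisms. Then
$N_t\cong M_{t+\eps}$.
\end{lemma}

\begin{proof}
In $M_{t-\eps}\to N_t\to M_{t+\eps}\to N_{t+2\eps}$, the middle map has both a
right and a left inverse.
\end{proof}

\subsection{Semi-algebraic filtrations}
Let $X=(X_1,\ldots,X_k)$ and $A=(A_1,\ldots,A_m)$. For a formula $\phi(A,X)$ and
$a\in\R^m$, write $S_a=\{x\in\R^k\mid\phi(a,x)\}$.

\begin{theorem}\label{thm:barcode}
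There is an algorithm whose input is
\begin{enumerate}[1.]
\item a formula $\phi(A,X)$ of format $(s,d,\tau)$;
\item a polynomial $P\in\Z[A,X]$ of degree at most $d$ and bit size at most
$\tau$;
\item a point $a\in\D^m$;
\end{enumerate}
and whose output is $\mathcal B_p(S_a,P(a,\cdot))$ for all $p\ge0$, with the
endpoints given by Thom encodings. Its complexity is $(sd\tau)^{(k+m)^{O(1)}}$.
For $m=0$ it uses $(sd\tau)^{k^{O(1)}}$ bit operations.
\end{theorem}

Any input over $\D$ with $m$ non-zero coefficients has this form, with one
parameter for each coefficient. So the complexity over $\D$ is at most
exponential in a polynomial of the input size. For instance, it is
$2^{k^{O(1)}}$ for $k^{O(1)}$ polynomials of bounded degree with arbitrary
coefficients in $\D$.

\begin{theorem}\label{thm:homology}
Let $S\subset\RR^k$ be defined by a formula of format $(s,d,\tau)$. With
$(sd\tau)^{k^{O(1)}}$ bit operations one can compute a simplicial complex $K$
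such that $\HH_p(K;\Z)\cong\HH_p(S;\Z)$ for all $p\le k$, and hence all the
integral homology groups of $S$. The Betti numbers of $S$ can be computed in
space $(k\log(sd\tau))^{O(1)}$.
\end{theorem}

Together with \cite{BC}, this shows that computing the list of all Betti numbers
is $\mathsf{FPSPACE}$-complete.

Both theorems follow from the next one. We write $I=[-1,1]$, and Lipschitz
constants refer to the maximum norm.

\begin{theorem}\label{thm:approx}
Let $g:I^k\to\RR$ be $2^L$-Lipschitz, where $L\ge1$ is a given integer, and let
its graph be given by a formula of format $(s,d,\tau)$. With
$(sd\tau L)^{k^{O(1)}}$ bit operations one can compute a simplicial complex $K$
and a function $f:K\to\Q$, monotone under inclusion of simplices, with the
following property. For $p\le k$ and any coefficient group, the modules
$\HH_p(\{g\le t\})$ and $\HH_p(\{f\le t\})$ are $2^{-L}$-interleaved.
\end{theorem}

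\section{Continuous to finite filtration}\label{sec:finite}

In this section we work over $\RR$.

\subsection{Outline of the reduction}
We eliminate the variables one at a time. When $j$ variables remain, the filtered
space is encoded by a simplicial complex carrying one function on $I^j$ for each
simplex. To eliminate $x_j$ we mark the local minima of each function in the
$x_j$-direction, and we make the marks the vertices of a new complex. A new
simplex involves only the faces of one old simplex. The size of the complex is
therefore multiplied at each step by a singly exponential factor, and is never
raised to a power.

With exact marks, degrees would be raised to a power at each step, as in
cylindrical algebraic decomposition. So we replace the marks by approximations
whose size depends on the precision but not on the degree of the function being
marked. In constructing these approximations we only differentiate and add one
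equation at a time. We never use two points of the same variety at once, and so
degrees grow by a singly exponential factor at each step.

Finally, the homology of a set given by integer polynomials is visible at a scale
$2^{-L}$ with $L$ singly exponential. Thus approximations suffice for exact
answers.

\subsection{Eliminating one variable}

\begin{definition}
A \emph{system} $\mathcal S$ on $I^j$ consists of a finite simplicial complex $K$
and continuous semi-algebraic functions $g_\sigma:I^j\to\RR$, one for each
non-empty simplex $\sigma$, with $g_\sigma\le g_{\sigma'}$ whenever
$\sigma\subset\sigma'$. It defines the increasing family of compact
semi-algebraic sets
\[
|\mathcal S|_t=\bigcup_{\sigma\in K}|\sigma|\times\{g_\sigma\le t\}
=\{(z,x)\in|K|\times I^j\mid g_{\supp z}(x)\le t\}.
\]
\end{definition}

A function on $I^k$ is a system whose complex is a point. A system on $I^0$ is a
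filtered simplicial complex.

Let $j\ge1$, and write points of $I^j$ as $(x,y)$ with $y\in I$. For continuous
$g:I^j\to\RR$, let $g[x;y,y']$ be the maximum of $g(x,\cdot)$ on the closed
segment joining $y$ and $y'$.

\begin{definition}
A finite set $W$ of continuous semi-algebraic functions $I^{j-1}\to I$ is a set
of \emph{$\eta$-markers} for $g$ if
\[
\min_{w\in W}g[x;y,w(x)]\le g(x,y)+\eta\qquad\text{for all }(x,y)\in I^j.
\]
\end{definition}

Let $\mathcal S=(K,(g_\sigma))$ be a system on $I^j$ with $\dim K\le k+1$, and
let $W_\sigma$ be a set of $\eta$-markers for $g_\sigma$. Let $\widehat K$ be the
complex whose vertices are the pairs $(\sigma,w)$ with $w\in W_\sigma$. Its
simplices are the sets of vertices whose first entries are totally ordered by
inclusion, with repetitions allowed. For $\theta\in\widehat K$ put
\begin{equation}\label{eq:new}
g'_\theta(x)=\max\bigl\{\,g_\sigma[x;w(x),w'(x)]+\eta\dim\sigma\ \bigm|\
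(\sigma,w),(\sigma',w')\in\theta,\ \sigma\subseteq\sigma'\,\bigr\}.
\end{equation}
This defines a system $\widehat{\mathcal S}$ on $I^{j-1}$. Let $\mathcal S'$ be
its restriction to the $(k+1)$-skeleton $K'$ of $\widehat K$. Each simplex of
$K'$ has at most $k+2$ vertices, whose first entries are faces of one simplex of
$K$. Hence
\begin{equation}\label{eq:size}
\card K'\le\card K\cdot\bigl(2^{k+2}\max_\sigma\card W_\sigma\bigr)^{k+2}.
\end{equation}

\begin{proposition}\label{prop:elim}
For $p\le k$ and any coefficient group, the modules $\HH_p(|\mathcal S|_t)$ and
$\HH_p(|\mathcal S'|_t)$ are $(k+2)\eta$-interleaved.
\end{proposition}

\begin{proof}
For a vertex $v=(\sigma,w)$ put $f_v(x,y)=g_\sigma[x;y,w(x)]+\eta\dim\sigma$, and
let $\bar g_\sigma=\min_{w\in W_\sigma}f_{(\sigma,w)}$. Then
\[
g_\sigma+\eta\dim\sigma\le\bar g_\sigma\le g_\sigma+\eta(\dim\sigma+1).
\]
So $\bar{\mathcal S}=(K,(\bar g_\sigma))$ is again a system, and
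$|\mathcal S|_{t-(k+2)\eta}\subset|\bar{\mathcal S}|_t\subset|\mathcal S|_t$. It
suffices to prove that $\HH_p(|\bar{\mathcal S}|_t)\cong\HH_p(|\mathcal S'|_t)$
naturally in $t$.

Fix $x$ and $t$, and let $J_v=\{y\mid f_v(x,y)\le t\}$. This set is either empty
or the connected component of $\{y\mid g_\sigma(x,y)+\eta\dim\sigma\le t\}$ that
contains $w(x)$. We claim that for $\theta\in\widehat K$,
\begin{equation}\label{eq:nerve}
g'_\theta(x)\le t\iff\bigcap_{v\in\theta}J_v\ne\emptyset .
\end{equation}
Suppose the left side holds, and take $(\sigma',w')\in\theta$ with $\sigma'$
largest. Then $w'(x)$ lies in every $J_v$. Conversely, suppose the right side
holds, and let $v=(\sigma,w)$ and $v'=(\sigma',w')$ be in $\theta$ with
$\sigma\subseteq\sigma'$. The interval $J_{v'}$ meets $J_v$ and lies in the set
of which $J_v$ is a component. So $w'(x)\in J_{v'}\subset J_v$, which proves
\eqref{eq:nerve}.

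Let $Z_t$ be the set of $(z',z,x,y)\in|\widehat K|\times|K|\times I^{j}$ such
that $z\in|\sigma|$ and $f_v(x,y)\le t$ for every $v=(\sigma,w)\in\supp z'$. It
is compact and semi-algebraic. We consider two projections of $Z_t$.

The fiber over $(z',x)$ is $|\sigma_{\min}|\times\bigcap_{v\in\supp z'}J_v$,
where $\sigma_{\min}$ is the smallest first entry in $\supp z'$. This fiber is
convex. By \eqref{eq:nerve} it is non-empty exactly when
$(z',x)\in|\widehat{\mathcal S}|_t$.

The fiber over $(z,x,y)$ is the full subcomplex of $\widehat K$ on the vertices
$v=(\sigma,w)$ with $\sigma\supseteq\supp z$ and $f_v(x,y)\le t$. Since
$\bar g_\sigma$ increases with $\sigma$, this fiber is non-empty exactly when
$(z,x,y)\in|\bar{\mathcal S}|_t$. In that case it has a vertex with first entry
$\supp z$, and it is a cone with that vertex as apex.

A continuous semi-algebraic surjection of compact semi-algebraic sets with
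contractible fibers is a homotopy equivalence, by Smale's theorem \cite{Smale}.
We thus have homotopy equivalences
$|\widehat{\mathcal S}|_t\leftarrow Z_t\to|\bar{\mathcal S}|_t$, which commute
with the inclusions as $t$ grows.

Finally, $|\widehat{\mathcal S}|_t$ is obtained from $|\mathcal S'|_t$ by
attaching the sets $|\theta|\times\{g'_\theta\le t\}$ along
$\partial|\theta|\times\{g'_\theta\le t\}$, for $\dim\theta\ge k+2$. This adds
only cells of dimension at least $k+2$, and does not change $\HH_p$ for
$p\le k$.
\end{proof}

\subsection{Approximating algebraic functions}
Let $\chi(u)=\max(-1,\min(1,u))$. A number has \emph{height at most $\lambda$} if
it lies in $2^{-\lambda}\Z\cap[-2^\lambda,2^\lambda]$. A polynomial has height at
most $\lambda$ if its coefficients do and its degree in each variable is at most
$\lambda$.

\begin{definition}
A \emph{chart} in $n$ variables is a map $u:\RR^n\to I^n$ given recursively by
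\[
u_i=\chi\bigl((x_i-b_i(u_1,\ldots,u_{i-1}))/\rho_i\bigr),\qquad 1\le i\le n,
\]
with polynomials $b_i$ and numbers $\rho_i>0$. A \emph{Taylor function} is a
function $w(x)=\chi(Q(u(x)))$, where $u$ is a chart and $Q$ is a polynomial. It
has height at most $\lambda$ if $Q$ and all the $b_i,\rho_i$ do.
\end{definition}

A polynomial of height at most $\lambda$ is $2^{(2n+2)\lambda}$-Lipschitz on
$I^n$. By induction along the chart, a Taylor function of height at most
$\lambda$ in $n<k$ variables is therefore
\begin{equation}\label{eq:lip}
2^{3k^2\lambda}\text{-Lipschitz on }\RR^n.
\end{equation}

For $n\ge1$, call $B\subset\RR^n$ \emph{$(N,\eps)$-thin} if it contains at most
$NM^{n-1}$ points of every grid $\Gamma_1\times\cdots\times\Gamma_n$ in which
each $\Gamma_i$ consists of $M$ points at mutual distances at least $\eps$. For
$n=0$, thin means empty. The numbers $N$ add under unions. Thinness is preserved
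when $\eps$ is increased and when $B$ is replaced by $B\times\RR$. The zero set
of a non-zero polynomial of degree at most $E$ is $(E,\eps)$-thin for every
$\eps$, by the Schwartz--Zippel lemma.

\begin{proposition}\label{prop:approx}
Let $F\in\Z[X_1,\ldots,X_{n+1}]$ be non-zero, of degree at most $E$ and bit size
at most $\tau$, where $E\ge2$. Let $L\ge32$ and $N=(EL)^{c(n+1)^4}$, where $c$ is
a suitable absolute constant. There are an $(N,2^{-L})$-thin set $B\subset\RR^n$
and a set $W$ of at most $N$ Taylor functions of height at most $5^nL$ such that
\[
(x,y)\in I^{n}\times I,\quad F(x,y)=0,\quad x\notin B
\quad\Longrightarrow\quad\min_{w\in W}|y-w(x)|\le2^{-L}.
\]
The set $W$ can be computed with $\tau^{O(1)}(EL)^{(n+1)^{O(1)}}$ bit operations.
\end{proposition}

The proof is a recursion on the following objects. Let $\Omega=(-2,2)^{n+1}$ and
$\Theta=\prod_{i=1}^{n+1}(4-X_i^2)$. For $0\le j\le n$, a \emph{$j$-datum}
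consists of integer polynomials $G_{j+1},\ldots,G_{n+1},\Pi$ in
$X_1,\ldots,X_{n+1}$ and rational functions $h_1,\ldots,h_\mu$, such that
\begin{enumerate}[(a)]
\item $\Pi$ is divisible by $\Theta$ and by
$J=\det(\partial G_i/\partial X_{i'})_{j<i,i'\le n+1}$;
\item each $\Pi h_\nu$ is an integer polynomial.
\end{enumerate}
Its \emph{degree} is the largest degree of the $G_i$, $\Pi$ and $\Pi h_\nu$. Put
\[
V=\{\zeta\in\Omega\mid G_{j+1}(\zeta)=\cdots=G_{n+1}(\zeta)=0,\
\Pi(\zeta)\ne0\}.
\]
The projection $\pi_j:V\to\RR^j$ to the first $j$ coordinates is a local
diffeomorphism. Data with $\Pi=0$ have $V=\emptyset$ and are discarded.

\begin{lemma}\label{lem:recursion}
Given a $j$-datum and $L\ge32$, the construction below produces a finite list of
tuples $(u,Q_1,\ldots,Q_\mu)$, each consisting of a chart and polynomials in $j$
variables of height at most $5^jL$. There is a set $B\subset\RR^j$,
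$(N,2^{-L})$-thin for an $N$ specified in the proof, with the following property.
If $\zeta\in V$, $\pi_j\zeta\notin B$ and $\max_\nu|h_\nu(\zeta)|\le2^L$, then
some tuple satisfies
\[
|h_\nu(\zeta)-Q_\nu(u(\pi_j\zeta))|\le2^{-L}\qquad\text{for all }\nu .
\]
\end{lemma}

\begin{proof}
If $j=0$, then $V$ is finite. For each relevant $\zeta$ we list the values
$h_\nu(\zeta)$, rounded towards zero to multiples of $2^{-L}$. Now let $j\ge1$,
let the datum have degree at most $E$, and put $r=3L$.

\smallskip\noindent\emph{Step 1: differentiation.}
Define derivations
\[
\mathcal Df=\det\frac{\partial(f,G_{j+1},\ldots,G_{n+1})}
{\partial(X_j,\ldots,X_{n+1})},\qquad \partial=J^{-1}\mathcal D.
\]
Then $\partial$ annihilates $X_1,\ldots,X_{j-1}$ and the $G_i$, and
$\partial X_j=1$. So it is the derivative with respect to $x_j$ along each of the
curves $V_{x'}=V\cap\pi_{j-1}^{-1}(x')$. For a polynomial $Q$,
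\begin{equation}\label{eq:derive}
\partial(Q/\Pi^i)=(\Pi/J)\,(\Pi\,\mathcal DQ-iQ\,\mathcal D\Pi)\,/\,\Pi^{i+2},
\end{equation}
and $\deg\mathcal DQ\le\deg Q+(n+1)E$. Consider the family
\[
\Psi=\{\partial\Pi/\Pi\}\cup\{\partial^ih_\nu\mid0\le i\le r,\ 1\le\nu\le\mu\}.
\]
For $\varphi\in\Psi$, both $\Pi^{2r+1}\varphi$ and $\Pi^{2r+3}\partial\varphi$
are integer polynomials of degree $O((n+1)rE)$. Let $E'=O((n+1)rE)$ bound these
degrees and the degrees of the data defined in Step 4. Let $\beta$ be the least
power of two with $\beta\ge(2E'+2)^{n+2}$.

An algebraic subset of $\RR^{n+2}$ defined in degree at most $E'+1$ has at most
$\beta$ connected components \cite{Milnor}. We apply this with one extra variable
to invert $\Pi$, noting that $\Pi$ vanishes on the boundary of $\Omega$. For
every $x'$ and $\varphi\in\Psi$ it gives the following two facts.
\begin{enumerate}[(i)]
\item The function $\varphi|_{V_{x'}}$ has at most $\beta$ critical values,
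since it is constant on each component of $\{\partial\varphi=0\}$.
\item For each $\gamma$, at most $\beta$ points of $V_{x'}$ satisfy
$\varphi=\gamma$ and $\partial\varphi\ne0$, since they are isolated in the level
set.
\end{enumerate}

\smallskip\noindent\emph{Step 2: base points.}
Let $T=(L+3)(r+1)$ and
\[
\mathcal L=\{\pm2^\alpha(1+i/\beta)\mid \alpha,i\in\Z,\ 0\le\alpha\le T,\
0\le i\le\beta\}.
\]
Call $\zeta\in V_{x'}$ a \emph{base point} if $\varphi(\zeta)\in\mathcal L$ and
$\partial\varphi(\zeta)\ne0$ for some $\varphi\in\Psi$. By (ii) there are at most
$N_0=\beta\card\Psi\card\mathcal L$ base points on $V_{x'}$. Each of the bands
$\pm[2^\alpha,2^{\alpha+1}]$, $0\le\alpha\le T$, contains $\beta+1$ elements of
$\mathcal L$. So by (i), if some $\varphi\in\Psi$ takes all the values in a band
on a subset of $V_{x'}$, that subset contains a base point.

The coordinate $x_j$ maps each component of $V_{x'}$ diffeomorphically onto an
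open interval in $(-2,2)$. At both ends $\Pi\to0$, because a limit point with
$\Pi\ne0$ would lie in $\Omega$ and hence in the component. Thus
$\log|\Pi|\to-\infty$ at both ends of a bounded interval, and its derivative
$\partial\Pi/\Pi$ takes every real value. In particular, every component contains
a base point.

Remove the base points from $V_{x'}$, and call the components of the remainder
\emph{arcs}. Every arc has a base point as one of its endpoints, so there are at
most $2N_0$ arcs. The \emph{length} of an arc is the length of its image under
$x_j$. Let $B_0\subset\RR^j$ be the projection of all base points and all arcs of
length less than $2^{-L}$, for all $x'$. It meets each line in the
$x_j$-direction in at most $3N_0$ points and intervals shorter than $2^{-L}$.
Hence it is $(3N_0,2^{-L})$-thin.

\smallskip\noindent\emph{Step 3: Taylor expansion.}
No $\varphi\in\Psi$ crosses a whole band on an arc. Therefore:
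\begin{equation}\label{eq:stable}
\begin{gathered}
\text{if }1\le M\le2^T\text{ and }|\varphi|\le M\text{ at one point of an arc,}\\
\text{then }|\varphi|\le4M\text{ on the whole arc.}
\end{gathered}
\end{equation}
Let $\zeta\in V$ satisfy $\pi_j\zeta=(x',x_j)\notin B_0$ and
$\max_\nu|h_\nu(\zeta)|\le2^L$. It lies on an arc of length
$\omega\in[2^{-L},4]$. We claim that on this arc
\begin{equation}\label{eq:cauchy}
|\partial^ih_\nu|\le M_i:=2^{L+2}(8/\omega)^i,\qquad 0\le i\le r.
\end{equation}
For $i=0$ this is \eqref{eq:stable}. If it holds for some $i<r$, then
$|\partial^{i+1}h_\nu|\le2M_i/\omega$ at some point, since otherwise
$\partial^ih_\nu$ would vary by more than $2M_i$. As
$1\le2M_i/\omega\le M_r\le2^T$, the claim for $i+1$ follows from
\eqref{eq:stable}.

Let $\zeta'$ be a base point that is an endpoint of the arc, and let $b$ be its
$j$-th coordinate. Let $\rho$ be the power of two with $\omega\le\rho<2\omega$,
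so that $2^{-L}\le\rho\le4$. Put
\[
\xi=(x_j-b)/\rho\in I,\qquad c_{\nu,i}=\rho^i\,\partial^ih_\nu(\zeta')/i!\,.
\]
By \eqref{eq:cauchy}, $|c_{\nu,i}|\le2^{L+2}16^i/i!$. Hence
$|c_{\nu,i}|\le2^{L+26}$ and $\sum_ii|c_{\nu,i}|\le2^{L+30}$. Taylor's formula
gives
\begin{equation}\label{eq:taylor}
\Bigl|h_\nu(\zeta)-\sum_{i<r}c_{\nu,i}\xi^i\Bigr|\le\frac{M_r\omega^r}{r!}
=\frac{2^{L+2}8^r}{r!}\le2^{L+2-r}\le2^{-L-1}.
\end{equation}

\smallskip\noindent\emph{Step 4: recursion.}
For each $\varphi\in\Psi$, each $\gamma\in\mathcal L$ and each power of two
$\rho\in[2^{-L},4]$, define a $(j-1)$-datum as follows. Adjoin the polynomial
$G_j=\beta\,\Pi^{2r+1}(\varphi-\gamma)$, so that the new Jacobian is
$J'=\mathcal DG_j$. Put $\Pi'=r!\,2^{rL}\Pi^{2r+1}J'$. Take as functions $X_j$
and all the $\rho^i\partial^ih_\nu/i!$ with $i<r$. Where $G_j=0$ on $V$ we have
$J'=\beta J\Pi^{2r+1}\partial\varphi$. So the new set is
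\[
V'=\{\zeta\in V\mid\varphi(\zeta)=\gamma,\ \partial\varphi(\zeta)\ne0\}.
\]

Apply the lemma to each new datum with $5L$ in place of $L$, obtaining a list and
a thin set $B'$. An entry of that list consists of a chart $u'$ in $j-1$
variables and polynomials $\tilde b$ and $\tilde c_{\nu,i}$. From it we form the
tuple
\[
u=(u',u_j),\qquad u_j=\chi\bigl((x_j-\tilde b(u'))/\rho\bigr),\qquad
Q_\nu=\sum_{i<r}\tilde c_{\nu,i}(U_1,\ldots,U_{j-1})\,U_j^i .
\]
Its height is at most $5^{j-1}\cdot5L$. Let $B$ be the union of $B_0$ and all the
sets $B'\times\RR$. Its thinness constant $N$ is $3N_0$ plus the sum of the
constants of the sets $B'$.

Suppose now that the point $\zeta$ of Step 3 has $\pi_j\zeta\notin B$. The base
point $\zeta'$ belongs to one of the sets $V'$ formed with the $\rho$ of Step 3,
and $\pi_{j-1}\zeta'=x'\notin B'$. The values of the new functions at $\zeta'$
are $b$ and the $c_{\nu,i}$, all at most $2^{5L}$ in absolute value. So some
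entry approximates all of them within $2^{-5L}$. For this entry
$|u_j-\xi|\le2^{-4L}$, and
\[
\Bigl|Q_\nu(u)-\sum_{i<r}c_{\nu,i}\xi^i\Bigr|\le r\,2^{-5L}+2^{L+30}\,2^{-4L}
\le2^{-L-1}.
\]
Together with \eqref{eq:taylor}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
The points $x$ with $F(x,\cdot)\equiv0$ lie in the zero set of a non-zero
polynomial of degree at most $E$, and we put them in $B$. For any other $x$, each
root of $F(x,\cdot)$ is a simple root of $\partial^iF/\partial X_{n+1}^i$ for
some $0\le i<E$. Apply Lemma~\ref{lem:recursion} to the $n$-data
\[
G_{n+1}=\partial^iF/\partial X_{n+1}^i,\qquad
\Pi=\Theta\cdot\partial G_{n+1}/\partial X_{n+1},\qquad h_1=X_{n+1},
\]
and let $W$ consist of the functions $\chi(Q_1(u))$.

It remains to count. The recursion has depth $n$, and $r\le3\cdot5^nL$
throughout. At each level the degree is multiplied by $O((n+1)r)$, and the number
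of functions by at most $r+1$. Both therefore stay below $(EL)^{O((n+1)^2)}$.
Hence $\beta$, $N_0$, the number of children of a datum, and the number of points
of a $0$-datum are all at most $(EL)^{O((n+1)^3)}$. The recursion tree has
$(EL)^{O((n+1)^4)}$ nodes. This bounds $\card W$ and the thinness constant.

By \eqref{eq:derive}, bit sizes are multiplied by at most $(EL)^{(n+1)^{O(1)}}$
at each level. Apart from polynomial arithmetic, the only computation is the
evaluation of rational functions on the finite sets belonging to the $0$-data.
This is operation (Ev) of Section~\ref{sec:prelim}.
\end{proof}

\subsection{From semi-algebraic sets to sub-level sets}\label{sec:sublevel}
Let $\phi(A,X)$ have format $(s,d,\tau)$. We introduce $2k+3$ positive parameters
\[
e=(e_0,\ldots,e_{2k+2})=(\varrho,\delta_k,\eps_k,\ldots,\delta_0,\eps_0).
\]
Rewrite $\phi$ without negations, and replace each polynomial $h(A,X)$ by
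$\varrho^dh(A,X/\varrho)$. Take the conjunction with $4\|X\|_2^2-1<0$. Then take
the conjunction with $(h>0\vee h=0\vee h<0)$ for every polynomial $h$ now
present. For fixed $a$ and small $\varrho$, the resulting formula $\phi'$ defines
a rescaled copy of the intersection of $S_a$ with a large ball. This is homotopy
equivalent to $S_a$, by Hardt triviality.

Let $g^{(i)}$ be obtained from $\phi'$ by replacing $\wedge$ by $\max$, $\vee$ by
$\min$, and the atoms $h>0$, $h<0$, $h=0$ by
\[
\delta_i-h,\qquad\delta_i+h,\qquad\max(h-\eps_i,-h-\eps_i)
\]
respectively. Put $g_{a,e}=\min_{0\le i\le k}g^{(i)}$. Since
$g_{a,e}\ge4\|x\|_2^2-1$, the set $\{g_{a,e}\le1\}$ lies in the interior of
$I^k$.

We use \cite[Theorem 1.10]{GV} in the following form. Write a bounded
semi-algebraic subset of $\RR^k$ as a union of realizations of sign conditions.
In each of them replace $h>0$, $h<0$, $h=0$ by $h\ge\delta_i$, $h\le-\delta_i$,
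$|h|\le\eps_i$, and take the union of the results over $0\le i\le k$. For
$0<\eps_0\ll\delta_0\ll\cdots\ll\eps_k\ll\delta_k\ll1$, this union is homotopy
equivalent to the original set. For $\phi'$ the union is $\{g_{a,e}\le0\}$.
(Unrealizable sign conditions contribute nothing when $\eps_i\ll\delta_i$, by
compactness.) Thus
\begin{equation}\label{eq:GV}
\{g_{a,e}\le0\}\simeq S_a\qquad\text{for }0<e_{2k+2}\ll\cdots\ll e_0\ll1 .
\end{equation}
We need an explicit range of $e$ in which the homology is already correct.

The function $g_{a,e}$ is built by $\min$ and $\max$ from $O(ks)$ polynomials
$q_i(a,e,x)$. Call $t$ \emph{critical} for $(a,e)$ if, for some $x\in I^k$, the
convex hull of
\[
\{\nabla_xq_i(a,e,x)\mid q_i(a,e,x)=t\}
\]
contains $0$. The set of critical triples $(a,e,t)$ is closed. The next lemma is
standard.

\begin{lemma}\label{lem:morse}
Each $(a,e)$ has finitely many critical values. If $e>0$, $t_1\le t_2\le1$, and
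$[t_1,t_2]$ contains no critical value, then $\{g_{a,e}\le t_1\}$ is a
deformation retract of $\{g_{a,e}\le t_2\}$.
\end{lemma}

\begin{proof}
Fix a set of indices. Consider the semi-algebraic set on which the corresponding
$q_i$ are equal and a convex combination of their gradients vanishes. Along a
semi-algebraic path in this set, the common value has derivative zero at all but
finitely many points. So it is constant on each of the finitely many components.
This proves the first statement.

At each point $x$ of the compact set $g_{a,e}^{-1}[t_1,t_2]$ there is a vector
whose inner product with $\nabla_xq_i$ is less than $-1$ for all $i$ with
$q_i=g_{a,e}$ at $x$. The same vector works near $x$. A partition of unity gives
a compactly supported smooth vector field along which $g_{a,e}$ decreases at rate
at least $1$ near this set. Following its flow until the level $t_1$ is reached
gives the retraction.
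\end{proof}

Let $\mathcal C=\{(a,e)\mid0\text{ is critical for }(a,e)\}$. Let $\mathcal F$ be
the set of polynomials in a quantifier-free description of $\mathcal C$, and let
$\Delta\ge1$ bound their degrees. Regard them as polynomials in $e$, and let
$\mathcal H\subset\Z[A]$ be the list of all their coefficients. For
$0<\kappa<1$ put
\[
U_\kappa=\{e\mid0<e_0\le\kappa,\ \ 0<e_{i+1}\le\kappa e_i^\Delta
\text{ for }0\le i\le 2k+1\}.
\]
Say that $\kappa$ is \emph{small for $a$} if
$\kappa\sum_{H\in\mathcal H}|H(a)|<|H'(a)|$ for all $H'\in\mathcal H$ with
$H'(a)\ne0$.

\begin{proposition}\label{prop:sublevel}
\begin{enumerate}[(a)]
\item If $\kappa$ is small for $a$ and $e\in U_\kappa$, then
$(a,e)\notin\mathcal C$ and $\HH_*(\{g_{a,e}\le0\})\cong\HH_*(S_a)$.
\item Up to isomorphism, $\HH_*(S_a)$ is constant on each connected component of
the realization of a sign condition on $\mathcal H$.
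\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $\HH_*(\{g_{a,e}\le0\})$ is locally constant on
$\{e>0\}\setminus\mathcal C$. A point of this set has a neighborhood on which,
for some $0<\gamma<1/2$, the interval $[-2\gamma,2\gamma]$ contains no critical
value and the functions $g_{a,e}$ differ by at most $\gamma$ on $I^k$. Their
sub-level sets are then $\gamma$-interleaved, and Lemmas~\ref{lem:morse}
and~\ref{lem:window} apply.

Let $\mathbf v$ have entry $0$ at $\varrho$, entries $-1$ at the $\delta_i$, and
entries $1$ at the $\eps_i$. Then
\begin{equation}\label{eq:shift}
q_i(a,e+t\mathbf v,x)=q_i(a,e,x)-t .
\end{equation}
By Lemma~\ref{lem:morse}, the fiber $\mathcal C_a$ meets every line with
direction $\mathbf v$ in a finite set. So it has empty interior. It is therefore
contained in the union of the zero sets of those $F(a,\cdot)$, $F\in\mathcal F$,
that are not identically zero.

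Take such an $F(a,\cdot)$ and $e\in U_\kappa$. Order the exponents
lexicographically, starting from the last variable, and let $\alpha$ be the least
one that occurs. Let $\alpha'$ be another one, and let $i$ be the last index at
which they differ. Then $e^{\alpha'}/e^\alpha\le e_ie_{i-1}^{-\Delta}\le\kappa$
if $i>0$, and $e^{\alpha'}/e^\alpha\le e_0\le\kappa$ if $i=0$. As $\kappa$ is
small for $a$, the term with exponent $\alpha$ outweighs all the others together.
So $F(a,e)\ne0$, and $(a,e)\notin\mathcal C$. The set $U_\kappa$ is connected and
contains points for which \eqref{eq:GV} holds. This proves (a).

For (b), join two points by a path on which the signs of $\mathcal H$ are
constant. By compactness, one $\kappa$ is small for every point of the path. Fix
$e\in U_\kappa$, and use (a) together with local constancy.
\end{proof}

\section{Algorithms and proofs of the theorems}\label{sec:algorithms}

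\subsection{Preliminaries}\label{sec:prelim}
We use the following known algorithms, for input of format $(s,d,\tau)$ in
$n\ge2$ variables altogether.
\begin{enumerate}
\item[(QE)] A bounded number of blocks of quantifiers can be eliminated with
$\tau^{O(1)}(sd)^{n^{O(1)}}$ bit operations. The length of the output formula and
its degrees are at most $(sd)^{n^{O(1)}}$, independently of $\tau$, and its bit
size is at most $\tau(sd)^{n^{O(1)}}$. This can be done in parallel time
$(n\log(sd\tau))^{O(1)}$ \cite{Renegar}. For coefficients in $\D$,
$(sd)^{n^{O(1)}}$ operations suffice \cite[Chapter 14]{BPR}.
\item[(CC)] Quantifier-free descriptions of the connected components of all
realizable sign conditions, and an algebraic point in each, can be computed with
$\tau^{O(1)}(sd)^{n^{O(1)}}$ bit operations \cite[Chapters 13 and 16]{BPR}.
\item[(Ev)] The values of $\mu$ rational functions of degree at most $d$ and bit
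size at most $\tau$, at each point of a finite semi-algebraic set, can be
computed to $L$ bits with $(sd\tau\mu L)^{n^{O(1)}}$ bit operations. The parallel
time is polynomial in the logarithm of this bound.
\end{enumerate}
Here (Ev) follows from (QE) and parallel univariate root approximation
\cite{Neff}. One projects the set to each axis to obtain isolating boxes, and
then applies (QE) once for each box and each function.

\subsection{Algorithm for computing markers}

\begin{algo}[Markers]\label{alg:markers}
\field{Input} An integer $\lambda\ge8$, and a $2^\lambda$-Lipschitz function
$g:I^j\to\RR$ with $1\le j\le k$. The relation $g\ge t$ is given by an
existential formula of format $(s',d',\tau')$ in $O(k^2)$ variables.
\field{Output} A set of $2^{-\lambda}$-markers for $g$, consisting of Taylor
functions of height at most $5^j\lambda$, provided that the number $N$ in Step 2
satisfies $N<2^\lambda$.
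\field{Procedure}
\begin{enumerate}[1.]
\item Let $n=j-1$. Use (QE) to describe the set $M$ of
$(x,y)\in I^n\times(-1,1)$ such that $g(x,z)>g(x,y)$ for all $z<y$ close to $y$,
and $g(x,z)\ge g(x,y)$ for all $z>y$ close to $y$. Let $F$ be the product of
$Y^2-1$ and the non-zero polynomials in this description.
\item Apply Proposition~\ref{prop:approx} to $F$ with $L=4\lambda$, obtaining $N$
and $W$.
\item Output the functions $x\mapsto w(x+v)$, for $w\in W$ and
$v\in2^{-L}\{-N,\ldots,N\}^n$.
\end{enumerate}
\field{Complexity} $\tau'^{\,O(1)}(s'd'\lambda)^{k^{O(1)}}$. Both $N$ and the
number of markers are at most $(s'd'\lambda)^{k^{O(1)}}$.
\end{algo}

\begin{proof}[Proof of correctness]
Translating by $v$ replaces $b_i$ by $b_i-v_i$ in the chart. So the output
consists of Taylor functions of height at most $5^nL+1\le5^j\lambda$.

Each $g(x,\cdot)$ is piecewise constant or strictly monotone, so the fibers $M_x$
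are finite. Thus $M$ has empty interior, and $F$ vanishes on it.

Let $(x,y)\in I^j$, and let $B$ be the thin set from
Proposition~\ref{prop:approx}. Choosing each sign to point towards the origin, we
obtain a grid $x+2^{-L}\prod_{i=1}^n(\pm\{0,\ldots,N\})$ inside $I^n$. It has
$(N+1)^n$ points, so it contains a point $x^*=x+v$ outside $B$.

Let $y^*$ be the leftmost minimizer of $g(x^*,\cdot)$ on the component of
$\{z\mid g(x^*,z)\le g(x^*,y)\}$ containing $y$. Then $g[x^*;y,y^*]=g(x^*,y)$,
and either $y^*=\pm1$ or $y^*\in M_{x^*}$. So $F(x^*,y^*)=0$, and some $w\in W$
satisfies $|w(x+v)-y^*|\le2^{-L}$. Both $x-x^*$ and $w(x+v)-y^*$ have norm at
most $(N+1)2^{-L}\le2^{-3\lambda}$. The Lipschitz condition now gives
\[
g[x;y,w(x+v)]\le g[x^*;y,y^*]+2^{-2\lambda}\le g(x,y)+2^{1-2\lambda}
\le g(x,y)+2^{-\lambda}.\qedhere
\]
\end{proof}

\begin{proof}[Complexity analysis]
The set $M$ is defined with a bounded number of quantifier blocks and $O(k^2)$
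variables. So $\deg F\le(s'd')^{k^{O(1)}}$, and the bounds follow from (QE) and
Proposition~\ref{prop:approx}.
\end{proof}

\subsection{Algorithm for reducing to a finite filtration}

\begin{algo}[Finite filtration]\label{alg:finite}
\field{Input} A function $g$ and an integer $L$ as in Theorem~\ref{thm:approx}.
\field{Output} A complex $K$ and a function $f$ as in Theorem~\ref{thm:approx}.
\field{Procedure}
\begin{enumerate}[1.]
\item Put $\lambda_k=(L+s+d+\tau+k)^{c_0}$, where $c_0$ is a large absolute
constant. Put $\lambda_{j-1}=4k^25^k\lambda_j$ and $\eta=2^{-\lambda_k}$. Let
$\mathcal S_k$ be the system consisting of a point and the function $g$.
\item For $j=k,\ldots,1$, apply Algorithm~\ref{alg:markers} with
$\lambda=\lambda_j$ to every function of $\mathcal S_j$, using the formula
described below. Then let $\mathcal S_{j-1}=\mathcal S_j'$, as defined by
\eqref{eq:new}.
\item With $\mathcal S_0=(K,(g_\sigma))$, output $K$ and
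$f(\sigma)=\eta\lceil g_\sigma/\eta\rceil$.
\end{enumerate}
\field{Complexity} $(sd\tau L)^{k^{O(1)}}$.
\end{algo}

\begin{proof}[Proof of correctness]
Let $\mathbf w=(w_i,w'_i)_{j<i\le k}$ be a sequence of pairs of Taylor functions
$I^{i-1}\to I$. For $(x_1,\ldots,x_j)\in I^j$, let $g_{\mathbf w}(x_1,\ldots,x_j)$
be the maximum of $g(x_1,\ldots,x_k)$ subject to the conditions
\[
x_i\text{ lies between }w_i(x_1,\ldots,x_{i-1})\text{ and }
w_i'(x_1,\ldots,x_{i-1}),\qquad j<i\le k .
\]
We show by descending induction on $j$ that each function $g_\sigma$ of
$\mathcal S_j$ has the following two properties.
\begin{enumerate}[(a)]
\item It is $2^{\lambda_j}$-Lipschitz.
\item It is the maximum of at most $(k+2)^{2(k-j)}$ functions
$g_{\mathbf w}+b\eta$, where $b$ is an integer with $0\le b\le(k+1)(k-j)$ and the
Taylor functions in $\mathbf w$ have height at most $\lambda_j$.
\end{enumerate}
Both hold for $j=k$. Assume them for some $j\ge1$.

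The graph of a Taylor function is described using at most $k$ auxiliary
variables, namely the $u_i$ and the value. By (b), the relation $g_\sigma\ge t$
is a disjunction of existential statements, each involving at most $2k$ Taylor
functions. The disjuncts can share their quantified variables. So the relation
has an existential description with $O(k^2)$ variables and
\begin{equation}\label{eq:format}
s'\le k^{O(k)}s,\qquad d'\le d+k\lambda_j,\qquad\tau'\le\lambda_j^{O(1)} .
\end{equation}
The degrees of the polynomials $F$ used at earlier stages do not enter these
bounds. Hence the number $N$ in Algorithm~\ref{alg:markers} is at most
$(sd\lambda_j)^{k^{c_1}}$, with $c_1$ absolute and independent of $c_0$. Since
$\lambda_j\ge(s+d+k)^{c_0}$, we have $N<2^{\lambda_j}$ once $c_0$ is large
enough. So Algorithm~\ref{alg:markers} returns $2^{-\lambda_j}$-markers, which
are in particular $\eta$-markers.

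These markers have height at most $5^k\lambda_j\le\lambda_{j-1}$. The maximum in
\eqref{eq:new} has at most $(k+2)^2$ terms, and each term adds one pair $(w,w')$
to $\mathbf w$. This gives (b) for $j-1$. By \eqref{eq:lip} the markers are
$2^{3k^25^k\lambda_j}$-Lipschitz. Parametrizing the segment from $w(x)$ to
$w'(x)$ linearly, we see that $g'_\theta$ has Lipschitz constant at most
$2^{\lambda_j}\cdot2^{3k^25^k\lambda_j}\le2^{\lambda_{j-1}}$. This gives (a).

By Proposition~\ref{prop:elim}, each of the $k$ stages contributes $(k+2)\eta$ to
the interleaving. The rounding in Step 3 preserves monotonicity and contributes
$\eta$. The total is $(k+1)^2\eta\le2^{-L}$.
\end{proof}

\begin{proof}[Complexity analysis]
We have $\lambda_j\le2^{O(k^2)}\lambda_k$ for all $j$. Let $\Sigma$ denote a
bound of the form $(sd\tau L)^{k^{O(1)}}$. By \eqref{eq:format}, each call to
Algorithm~\ref{alg:markers} costs at most $\Sigma$ and returns at most $\Sigma$
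markers. By \eqref{eq:size}, each complex has at most
$(2^{k+2}\Sigma)^{k(k+2)}$ simplices. The description in (b) also holds for
$j=0$, so Step 3 is carried out by (QE) and (Ev) within a bound of the same form.
\end{proof}

This proves Theorem~\ref{thm:approx}.

\subsection{Computing homology groups}

\begin{algo}[Homology]\label{alg:homology}
\field{Input} A formula $\phi(X)$ of format $(s,d,\tau)$, defining
$S\subset\RR^k$.
\field{Output} A complex with the same homology as $S$ in dimensions at most $k$.
\field{Procedure}
\begin{enumerate}[1.]
\item Use (QE) to compute $\mathcal F$, $\Delta$ and $\mathcal H$ as in
Section~\ref{sec:sublevel}, with $m=0$. Thus $\mathcal H$ is a list of integers.
\item Put $\kappa=(2+\sum_{H\in\mathcal H}|H|)^{-1}$, $e_0=\kappa$,
$e_{i+1}=\frac\kappa2(e_i/2)^\Delta$ and $\gamma=e_{2k+2}/2$. Let $g$ be the
restriction of $g_e$ to $I^k$.
\item Let $N_L$ be the a priori bound on the number of simplices output by
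Algorithm~\ref{alg:finite} for $g$ and $L$. Choose $L$ so that $g$ is
$2^L$-Lipschitz and $8(N_L+1)2^{-L}\le\gamma$. Run that algorithm to obtain $K$
and $f$.
\item Find $t$ such that $[t-2^{1-L},t+2^{1-L}]$ lies in $[0,\gamma]$ and
contains no value of $f$. Output the subcomplex $\{f\le t\}$.
\end{enumerate}
\field{Complexity} $(sd\tau)^{k^{O(1)}}$.
\end{algo}

\begin{proof}[Proof of correctness]
The number $\kappa$ is small in the sense of Proposition~\ref{prop:sublevel}. For
$|t|\le\gamma$, the point $e+t\mathbf v$ has first coordinate $\kappa$ and $i$-th
coordinate in $[e_i/2,3e_i/2]$. So it lies in $U_\kappa$. By \eqref{eq:shift} and
Proposition~\ref{prop:sublevel}(a), the interval $[-\gamma,\gamma]$ contains no
critical value. By Lemma~\ref{lem:morse}, all the inclusions among the sets
$\{g\le t\}$, $|t|\le\gamma$, are homotopy equivalences. These sets have the
homology of $S$.

The interval $[0,\gamma]$ contains $N_L+1$ disjoint closed intervals of length
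$2^{2-L}$, so Step 4 succeeds. The complex $\{f\le t'\}$ is constant for $t'$ in
the chosen interval. Theorem~\ref{thm:approx} and Lemma~\ref{lem:window} now give
$\HH_p(\{f\le t\})\cong\HH_p(S)$ for $p\le k$.
\end{proof}

\begin{proof}[Complexity analysis]
By Carath\'eodory's theorem, $\mathcal C$ is described by an existential formula
in $O(k^2)$ variables. Indeed, one quantifies over $x$, over $k+1$ weights, and
over $k+1$ vectors, each required to equal some $\nabla_xq_i$ with $q_i=0$. So
$\Delta$ and $\log(1/\kappa)$ are at most $(sd\tau)^{k^{O(1)}}$. The bit sizes of
the $e_i$ are at most $(\Delta+1)^{O(k)}\log(1/\kappa)$, which is a bound of the
same form. The same then holds for the format of the graph of $g$ and for the
logarithm of its Lipschitz constant. Since $\log N_L\le k^{O(1)}\log(sd\tau L)$,
we can take $L\le(sd\tau)^{k^{O(1)}}$ in Step 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
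We have $\HH_p(S)=0$ for $p>k$. The other groups are obtained from the output of
Algorithm~\ref{alg:homology} by computing Smith normal forms, which takes
polynomial time \cite{KB}.

For the space bound, let $\Sigma=(sd\tau)^{k^{O(1)}}$ bound the size of all
intermediate data. Carry out the recursion of Lemma~\ref{lem:recursion} level by
level. The whole computation then consists of $k^{O(1)}$ successive rounds. In
each round, one of the following operations is applied independently to the items
of a list:
\begin{itemize}
\item (QE) or (Ev);
\item enumerating tuples, or forming sums, iterated products and Jacobian
determinants of polynomials;
\item computing $\partial^ih$, which by \eqref{eq:derive} is an iterated product
of explicit matrices acting on coefficient vectors;
\item computing the rank of a boundary matrix \cite{Mulmuley}.
\end{itemize}
Each operation runs in parallel time $(\log\Sigma)^{O(1)}$, and hence in space
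$(\log\Sigma)^{O(1)}$ \cite{Borodin}. We compose the rounds by recomputing each
bit of an intermediate result when it is needed, so that their space requirements
add. The total is $(k\log(sd\tau))^{O(1)}$.
\end{proof}

\begin{remark}
We used only that $\HH_p$, for $p\le k$, is a homotopy functor that is unchanged
by attaching cells of dimension at least $k+2$. The $k$-th Postnikov section,
viewed as a functor to the homotopy category, has the same properties. So the
complex in Theorem~\ref{thm:homology} has the same homotopy $k$-type as $S$.
\end{remark}

\subsection{Computing barcodes of semi-algebraic filtrations}
For $\phi$ and $P$ as in Theorem~\ref{thm:barcode}, consider the family
\[
C_{a,u,v}=\bigl\{(x,y)\in S_a\times[0,1]\bigm| P(a,x)\le u,\ \text{ or }\
P(a,x)\le v\text{ and }y\in\{0,1\}\bigr\}.
\]
Let $u\le v$. The open subsets $\{y<1\}$ and $\{y>0\}$ of $C_{a,u,v}$ both
deformation retract onto copies of $(S_a)_{\le v}$. Their intersection is
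$(S_a)_{\le u}\times(0,1)$. Also $C_{a,u,u}=(S_a)_{\le u}\times[0,1]$. The
Mayer--Vietoris sequence therefore gives
\begin{equation}\label{eq:MV}
b_p^{u,v}+b_{p-1}^{u,v}=2b_p(C_{a,v,v})+b_{p-1}(C_{a,u,u})-b_p(C_{a,u,v}),
\end{equation}
where terms with subscript $-1$ are zero. This determines all the $b_p^{u,v}$
recursively from Betti numbers.

\begin{algo}[Barcodes]\label{alg:barcode}
\field{Input} $\phi$, $P$ and $a$ as in Theorem~\ref{thm:barcode}.
\field{Output} $\mathcal B_p(S_a,P(a,\cdot))$ for all $p$.
\field{Procedure}
\begin{enumerate}[1.]
\item Compute the list $\mathcal H\subset\Z[A,U,V]$ of
Section~\ref{sec:sublevel} for the family $C$. Use (CC) to obtain formulas
$\Phi_i(A,U,V)$ for the connected components of its sign conditions, and an
algebraic point $z_i$ in each.
\item Describe each coordinate of $z_i$ by an integer polynomial and a rational
isolating interval. Apply Theorem~\ref{thm:homology} to
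$\{z_i\}\times C_{z_i}\subset\RR^{m+k+3}$, and attach the resulting Betti numbers
to $\Phi_i$.
\item For every conjunction
$\Phi_i(A,U,V)\wedge\Phi_{i'}(A,U,U)\wedge\Phi_{i''}(A,V,V)$, compute the numbers
$b_p^{u,v}$ from \eqref{eq:MV}. Let $\mathrm{Iso}(A,U,V)$ be the disjunction of
the conjunctions for which $b_p^{u,v}=b_p^{u,u}=b_p^{v,v}$ for all $p$.
\item Substitute $a$ for $A$. Apply (QE) over $\D$ to
\[
\forall y>0\ \exists u,v\ \bigl(c-y<u\le v<c+y\ \wedge\
\neg\mathrm{Iso}(a,u,v)\bigr),
\]
and compute the ordered Thom encodings of its solutions $c$.
\item For each pair of cells $J_i,J_j$ with $i\le j$, find a conjunction from
Step 3 that holds at some $u\in J_i$ and $v\in J_j$ with $u\le v$. Read off
$b_p[i,j]$, and output the multiplicities \eqref{eq:mult}.
\end{enumerate}
\field{Complexity} $(sd\tau)^{(k+m)^{O(1)}}$.
\end{algo}

\begin{proof}[Proof of correctness]
By Proposition~\ref{prop:sublevel}(b), the Betti numbers attached to $\Phi_i$ are
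those of $C_z$ for every real point $z$ satisfying $\Phi_i$. We check that this
remains true over $\R$. Apply Hardt triviality to the family $C$ over the field
of real algebraic numbers. The resulting partition and trivializations extend to
both $\RR$ and $\R$. By the transfer principle, any $z\in\R^{m+2}$ lies in the
same part, and satisfies the same $\Phi_i$, as some real algebraic point $z'$.
Then $C_z$ and $C_{z'}$ have the same homology, which is unchanged by real closed
extension.

So Step 3 gives the correct ranks for $u\le v$, and $\mathrm{Iso}(a,u,v)$ holds
exactly when all the maps $i_p^{u,v}$ are isomorphisms. Step 4 therefore finds
the breakpoints, and Step 5 gives the barcodes by their definition.
\end{proof}

\begin{proof}[Complexity analysis]
Steps 1--3 involve only integers. By (QE) and (CC), the cost of Step 1, the
number of components, and the formats of the sets in Step 2 are all at most
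$(sd\tau)^{(k+m)^{O(1)}}$. Theorem~\ref{thm:homology} raises this bound to a
power $(k+m)^{O(1)}$, which preserves its form. After the substitution, Steps 4
and 5 involve at most four variables. Their cost is therefore polynomial in the
size of their input, both in operations in $\D$ and, when $m=0$, in bit
operations.
\end{proof}

This proves Theorem~\ref{thm:barcode}.

\section{Future work and open problems}\label{sec:future}
\begin{enumerate}[1.]
\item Can all the barcodes be computed with $(sd)^{k^{O(1)}}$ arithmetic
operations for arbitrary coefficients in $\D$, with no dependence on $m$ or
$\tau$? We have not been able to prove this. Our approximations need the smallest
features of the set to have size at least $2^{-L}$ with $L$ singly exponential,
and we secure this only by moving the parameters to an algebraic sample point.
\item The complex in Theorem~\ref{thm:homology} may have extra homology in
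dimension $k+1$. Can one compute a complex homotopy equivalent to $S$, or even a
triangulation of $S$, in singly exponential time?
\item We have made no attempt to minimize the exponent. Is $(sd\tau)^{O(k)}$
attainable?
\end{enumerate}

\end{document}
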